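\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\ent}{\mathsf H}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fl}[1]{\|#1\|_{\flat}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Mutual information for extensive-rank symmetric tensor estimation\\ with arbitrary priors and channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the factorization of a symmetric tensor of order $p\ge3$ and dimension $n$ whose rank is proportional to $n^{p-1}$, so that unknowns and observations are comparable in number. We prove a scalar variational formula for the asymptotic mutual information. It holds for even and odd $p$, for every centered i.i.d.\ prior of finite variance, and for general entrywise channels, including missing entries and noiseless quantization. As an application, the signs of a tensor with $\pm1$ factors asymptotically carry as much information as counting allows. The proof adds the rows of the factor matrix one at a time. It rests on the fact that, away from phase transitions, a posterior mean is close to a Lipschitz function of the data.
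\end{abstract}

\section{Introduction}

A tensor of order $p\ge3$ can have an identifiable decomposition with many more components than its dimension $n$. This is a main reason for preferring tensors to matrices in latent variable models. A symmetric tensor has about $n^p/p!$ distinct entries and $K$ components have $nK$ coordinates, so the natural limit is $K\asymp n^{p-1}$. We call this the \emph{extensive-rank} regime. Here the components interfere with one another as strongly as the noise interferes with each of them.

The statistical limits of tensor factorization are usually studied through the mutual information of the spiked model of \cite{RM}. The limit of this quantity was established for finite-rank matrices in \cite{LM}, and for rank-one tensors in \cite{Les,BM}. Luneau, Barbier and Macris \cite{LBM} treated any fixed rank at even order, and Chen, Mourrat and Xia \cite{CMX} removed the parity restriction. For matrices the rank has been allowed to grow slowly, as $o(n^{1/20})$ in \cite{Reeves} and, with a scalar formula, as $o(\sqrt{\ln n})$ in \cite{BKR}. For tensors, the recent work \cite{MR} reduces the fixed-rank formula to a scalar one and suggests that its method could reach ranks $o((\ln n)^{1/p})$.

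At high rank there are predictions from statistical physics. They treat the entries of the signal as Gaussian variables. This was done for matrices in \cite{Kab}, for very sparsely sampled tensors with $K\ll n$ in \cite{Cav}, and formally for non-symmetric tensors in \cite{Cheng}. The Gaussian ansatz is delicate: it was later found to fail for fully observed matrices of extensive rank \cite{Mai,Cav}.

In this work we prove that, for every $p\ge3$, the formula given by this ansatz is exact at extensive rank, whatever the prior and the channel. We use a cavity scheme \cite{ASS} on the rows of the factor matrix and identify the limit through a Hamilton--Jacobi equation, in the spirit of \cite{Mou}. A new row is observed through a generalized linear model, whose design is a tensor power of the old rows and is only partly known. The $K\times K$ overlap matrix has more entries than there are unknowns, so the usual matrix perturbation cannot control it. Three new ingredients replace that perturbation. First, an optimal transport argument shows that the posterior mean is nearly Lipschitz, and therefore nearly a polynomial of bounded degree in the underlying Gaussian variables. Second, this structure lets us replace the known part of the design by a Gaussian matrix, although its columns are dependent. Third, the unknown part of the design acts as white Gaussian noise. The cavity problem then becomes the one solved in \cite{GLM}.

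Section~\ref{s:model} states the results. Section~\ref{s:interp} sets up the interpolation and its sum-rule, from which Section~\ref{s:bounds} derives matching bounds. Section~\ref{s:deriv} proves the sum-rule using the three ingredients, which are established in Sections~\ref{s:overlap}, \ref{s:univ} and~\ref{s:gauss}. Section~\ref{s:concl} explains why the proof stops at $p=3$. The appendices contain approximation arguments, a Hessian computation and classical concentration tools.

\section{Extensive-rank symmetric tensor factorization}\label{s:model}

Let $X\in\R^{n\times K}$ have i.i.d.\ entries of law $P_X$, with mean zero and variance one. Its columns are $X_1,\dots,X_K$. For each subset $\mu\subset[n]$ of size $p$ we observe
\begin{equation}\label{model}
Y_\mu=\big(\varphi_1(S_\mu,\omega_\mu),\ \varphi_2(S_\mu,\omega_\mu)+Z_\mu\big),
\qquad S_\mu=\frac1{\sqrt K}\sum_{k=1}^K\prod_{i\in\mu}X_{ik}.
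\end{equation}
The $Z_\mu$ are standard Gaussian variables and the $\omega_\mu$ are standard Gaussian vectors of a fixed dimension, all independent. We assume that $\varphi_1$ takes finitely many integer values, that $|\varphi_2(s,\omega)|\le C|s|+b(\omega)$ with $\E b(\omega)^2<\infty$, and that for almost every $\omega$ both functions are almost everywhere continuous in $s$. Examples are additive Gaussian noise, noisy tensor completion (where $\varphi_1$ is the mask) and noiseless quantization (where $\varphi_2=0$). We also allow side information $\widetilde Y=\sqrt h\,X+\widetilde Z$, with $h\ge0$ and independent standard Gaussian noise $\widetilde Z$.

The formula involves two scalar channels. For $X_0\sim P_X$ and $Z_0\sim\cN(0,1)$, set
\[
\iota(r)=I(X_0;\sqrt r X_0+Z_0),\qquad \iota^*(q)=\sup_{r\ge0}\Big\{\iota(r)-\frac{r(1-q)}2\Big\}.
\]
For $Q\in[0,1]$ and independent $V,V'\sim\cN(0,1)$, let $Y_0$ be the output of the channel in \eqref{model} with input $\sqrt QV+\sqrt{1-Q}V'$, and set $\Psi(Q)=I(V';Y_0\mid V)$. This function is continuous, concave and nonincreasing (Appendix~\ref{a:scalar}). Define
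\begin{equation}\label{Phi}
\Phi(\alpha,h)=\min_{q\in[0,1]}\Big\{\iota^*(q)+\frac{h(1-q)}2+\alpha\Psi(q^p)\Big\}.
\end{equation}

\begin{theorem}[Mutual information at extensive rank]\label{th:main}
Let $p\ge3$, and let $n,K\to\infty$ with $\binom np/(nK)\to\alpha\in(0,\infty)$. Then, for every $h\ge0$,
\[
\lim\frac1{nK}I(X;Y,\widetilde Y)=\Phi(\alpha,h).
\]
\end{theorem}

For the Gaussian channel $Y_\mu=\sqrt\lambda S_\mu+Z_\mu$ we have $\Psi(Q)=\frac12\ln(1+\lambda(1-Q))$. This is the model of \cite{LBM}, without the entries having a repeated index, and the signal-to-noise ratio of \cite{LBM} corresponds to $p\alpha\lambda$.

\begin{corollary}[Optimal errors]
For all $h>0$ outside a countable set, the minimizer $q_*$ in \eqref{Phi} is unique and
\[
\frac1{nK}\E\|X-\E[X|Y,\widetilde Y]\|^2\to1-q_*.
\]
For the Gaussian channel with $h=0$, and all $\lambda>0$ outside a countable set, $q_*$ is unique and
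\[
\E\big(S_\mu-\E[S_\mu|Y]\big)^2\to\frac{1-q_*^p}{1+\lambda(1-q_*^p)}.
\]
\end{corollary}
\begin{proof}
The mutual information is concave in $h$, respectively $\lambda$, and its derivative is half the total error \cite{GSV}. The derivatives therefore converge wherever $\Phi$ is differentiable. At such a point, the derivative of $\Phi$ is that of the bracket in \eqref{Phi} at any minimizer.
\end{proof}

\begin{corollary}[Signs of a binary tensor]\label{cor:sign}
If $P_X$ is uniform on $\{\pm1\}$ and $Y_\mu=\operatorname{sign}(S_\mu)$, then for every $p\ge3$,
\[
\frac1{nK}I(X;Y)\to\min(\alpha,1)\ln2.
\]
\end{corollary}
Thus the signs have asymptotically full entropy when $\alpha\le1$, and they determine $X$ up to $o(nK)$ bits when $\alpha\ge1$. For comparison, the binary perceptron with a Gaussian design needs about $1.249$ signs per bit \cite{GLM}. The corollary is derived in Appendix~\ref{a:scalar}.

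\medskip
\noindent\textbf{Important remark:} By Appendix~\ref{a:scalar}, it suffices to prove Theorem~\ref{th:main} for \emph{smooth models}. In these, $X_{ik}=\psi(\gamma_{ik})$ with $\gamma_{ik}$ standard Gaussian and $\psi$ smooth, bounded and Lipschitz, and
\[
Y_\mu=\sqrt\lambda\,\varphi(S_\mu,\omega_\mu)+Z_\mu,\qquad \varphi\in C_c^\infty,\quad\lambda>0.
\]
We work with smooth models from now on. Theorem~\ref{th:main} then follows from two bounds.

\begin{theorem}[Upper bound]\label{th:up}
For a smooth model, $\limsup (nK)^{-1}I(X;Y,\widetilde Y)\le\Phi(\alpha,h)$.
\end{theorem}
\begin{theorem}[Lower bound]\label{th:low}
For a smooth model, $\liminf (nK)^{-1}I(X;Y,\widetilde Y)\ge\Phi(\alpha,h)$.
\end{theorem}

Throughout, $j=p-1\ge2$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean or Frobenius norm and inner product, $\|\cdot\|_r$ for Schatten norms, and $\ent$ for differential entropy.

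We recall some facts on Gaussian channels. Let $U\in\R^N$ be square integrable and let $\pi_\sigma$ be the density of $U_\sigma=U+\sqrt\sigma Z$. Put $g_\sigma=-\nabla\ln\pi_\sigma$ and $B_\sigma=\nabla g_\sigma$, evaluated at $U_\sigma$ inside expectations. Then $g_\sigma=\E[Z|U_\sigma]/\sqrt\sigma$ and $B_\sigma\preceq I/\sigma$, and
\begin{equation}\label{debruijn}
\cJ(\sigma):=\E\|g_\sigma\|^2=\E\Tr B_\sigma\le\frac N\sigma,\qquad
\frac{d}{d\sigma}\ent(U_\sigma)=\frac{\cJ(\sigma)}2,\qquad \cJ'(\sigma)=-\E\|B_\sigma\|^2.
\end{equation}
For any vector $U'$ coupled with $U_\sigma$, we have $\ent(U')\le-\E\ln\pi_\sigma(U')$. A Taylor expansion gives
\begin{equation}\label{cont}
\ent(U')-\ent(U_\sigma)\le\E\langle g_\sigma,U'-U_\sigma\rangle+\frac1{2\sigma}\E\|U'-U_\sigma\|^2 .
\end{equation}
In particular, when $\sigma\ge1$ and $\delta\le1$, changing $U$ by $\delta\sqrt N$ in $L^2$ changes the output entropy by at most $2\delta N$. The same holds for conditional entropies. We call this \emph{entropy continuity}; compare \cite{PW}.

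\section{Row-by-row interpolation}\label{s:interp}

We keep the rank $K$ and vary the number of rows. Let $I_N(h,\lambda)$ be the mutual information of the model with $N$ rows. For $t\in(0,1]$ define
\[
u_n(t,h,\lambda)=\frac{I_{\lfloor tn\rfloor}(h,\lambda)}{\lfloor tn\rfloor K}.
\]
A new row brings its side information and $\binom Nj$ outputs, so
\begin{equation}\label{incr}
0\le I_{N+1}-I_N-K\iota(h)\le C\binom Nj .
\end{equation}
The function $u_n$ is concave, nondecreasing and $\frac12$-Lipschitz in $h$. By entropy continuity it is locally Lipschitz in $\lambda$, uniformly in $n$. Every subsequence therefore has a further subsequence along which $u_n$ converges locally uniformly to a locally Lipschitz function $u$. We fix such a subsequence. By \eqref{incr}, $|u-\iota(h)|\le Ct$ and $|t\partial_tu|\le C$. Define
\[
\cH(t,h,q)=\min_{q'\in[0,1]}\Big\{\iota^*(q')+\frac{h(1-q')}2+p\alpha t^j\,\Psi(q^jq')\Big\}.
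\]
This function is Lipschitz in $(t,h)$. It is uniformly continuous, concave and nonincreasing in $q$, because $\Psi$ is continuous, concave and nonincreasing.

\begin{proposition}[Sum-rule]\label{p:sum}
For almost every $(h,\lambda)$ and every $t\in(0,1]$,
\[
t\,u(t,h,\lambda)=\int_0^t\cH\big(s,h,1-2\partial_hu(s,h,\lambda)\big)\,ds .
\]
\end{proposition}
\begin{proof}
The function $u$ is differentiable almost everywhere. At such points, Proposition~\ref{p:incr} in Section~\ref{s:deriv} gives the limit of $(I_{\lfloor sn\rfloor+1}-I_{\lfloor sn\rfloor})/K$. Sum the increments and use dominated convergence, which \eqref{incr} allows.
\end{proof}

\section{Matching bounds}\label{s:bounds}

Fix $\lambda$. Call a function $v(t,h)$ \emph{admissible} if it is concave, nondecreasing and $\frac12$-Lipschitz in $h$, Lipschitz in $\ln t$ uniformly in $h$, satisfies $|v-\iota(h)|\le Ct$, and solves almost everywhere
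\begin{equation}\label{HJ}
v+t\partial_tv=\cH(t,h,1-2\partial_hv).
\end{equation}
By the sum-rule, $u(\cdot,\cdot,\lambda)$ is admissible for almost every $\lambda$.

\subsection{A comparison principle}

\begin{lemma}\label{l:comp}
If $u$ and $v$ are admissible, then $u\le v$.
\end{lemma}
\begin{proof}
Use the variable $s=\ln t\le0$. Let $u^\epsilon$ be the average of $u(s-s',h+h')$ against a smooth density on $(0,\epsilon)^2$. By concavity of $\cH$ in $q$,
\[
u^\epsilon+\partial_su^\epsilon\le\cH(e^s,h,1-2\partial_hu^\epsilon)+C\epsilon .
\]
Suppose that $u-v>\delta>0$ somewhere. For small $\epsilon$ and $\eta$, the function $u^\epsilon-v-\eta(h+1/h)$ attains a maximum larger than $\delta/2$ at a point $(s_0,h_0)$ with $h_0>0$.

At $h_0$ the concave function $v(s_0,\cdot)$ is touched from below by a smooth function. It is therefore differentiable there, with $\partial_hv\ge\partial_hu^\epsilon-\eta$. By concavity, $\partial_hv(s,h)\to\partial_hv(s_0,h_0)$ as $(s,h)\to(s_0,h_0)$ through points where it exists. Integrating \eqref{HJ} near $(s_0,h_0)$ then shows that \eqref{HJ} holds at this point, with a left derivative in $s$. Maximality gives $\partial_sv\le\partial_su^\epsilon$. Hence, at $(s_0,h_0)$,
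\[
\delta/2\le u^\epsilon-v\le\cH(e^{s_0},h_0,1-2\partial_hu^\epsilon)-\cH(e^{s_0},h_0,1-2\partial_hv)+C\epsilon .
\]
Since $\cH$ is nonincreasing and uniformly continuous in $q$, this is impossible for small $\epsilon$ and $\eta$.
\end{proof}

\subsection{Proof of Theorems~\ref{th:up} and~\ref{th:low}}

We check that $v(t,h)=\Phi(\alpha t^j,h)$ is admissible. Concave duality gives $\Phi(0,h)=\iota(h)$, and the required bounds follow. At a point of differentiability, any minimizer $q$ satisfies
\[
q=1-2\partial_hv,\qquad t\partial_tv=j\alpha t^j\Psi(q^p).
\]
For every $q'$ we have $q^jq'\le(jq^p+q'^p)/p$, so $p\Psi(q^jq')\ge j\Psi(q^p)+\Psi(q'^p)$, with equality at $q'=q$. Therefore $\cH(t,h,q)=v+j\alpha t^j\Psi(q^p)$, which is \eqref{HJ}.

Lemma~\ref{l:comp} gives $u\le v$ for almost every $\lambda$, hence for every $\lambda$ by continuity. The subsequential limit $u$ was arbitrary, so taking $t=1$ proves Theorem~\ref{th:up}. Exchanging $u$ and $v$ proves Theorem~\ref{th:low}.\qed

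\section{Derivative of the interpolating mutual information}\label{s:deriv}

In Sections~\ref{s:deriv}--\ref{s:gauss} we fix a point $(t,h,\lambda)$, with $h>0$, at which $u$ is differentiable. We rename $\lfloor tn\rfloor$ as $n$ and set
\[
d=\binom nj,\qquad \beta=\lim\frac dK=p\alpha t^j,\qquad q=1-2\partial_hu,\qquad Q=q^j,\qquad\kappa=1-Q .
\]
Note that $K\asymp d\asymp n^j$.

\begin{proposition}[Increment due to one row]\label{p:incr}
We have $(I_{n+1}-I_n)/K\to\cH(t,h,q)$.
\end{proposition}

For $y\in\R^n$, let $a(y)=K^{-1/2}(\prod_{i\in b}y_i)_{|b|=j}\in\R^d$. For $x\in\R^{n\times K}$, let $A(x)$ be the matrix with columns $a(x_k)$. If $\xi\in\R^K$ is the new row, the new entries of the tensor form the vector $A(X)\xi$. Let $\cY=(Y,\widetilde Y)$ be the old data, and put $\bar A=\E[A(X)|\cY]$. For a deterministic $d\times K$ matrix $A$, define
\[
H_\sigma(A)=\ent\big(\sqrt\lambda\,\varphi(A\xi+\sqrt\kappa\,G,\omega)+\sqrt\sigma Z\ \big|\ \tilde\xi\,\big).
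\]
Here $\varphi$ acts entrywise, $\tilde\xi$ is the side information on $\xi$, and $G,\omega,Z$ are independent standard Gaussians. Let $\mathbf G$ be a $d\times K$ matrix with i.i.d.\ $\cN(0,1/K)$ entries.

\begin{proposition}[The known part of the design]\label{p:univ}
$\E H_1(\bar A)=\E H_1(\sqrt Q\,\mathbf G)+o(K)$.
\end{proposition}

\begin{proposition}[The unknown part of the design]\label{p:gauss}
On an extended probability space there is $G\sim\cN(0,I_d)$, independent of $(\cY,\xi)$, such that $\E\|(A(X)-\bar A)\xi-\sqrt\kappa\,G\|^2=o(K)$.
\end{proposition}

These are proved in Sections~\ref{s:univ} and~\ref{s:gauss}. We also use the formula for generalized linear models.

\begin{lemma}\label{l:glm}
Let $P_X$ be bounded. Let $Y'=\chi(\mathbf G\xi,\omega)+Z$, where $\chi(s,\omega)$ is continuous in $s$ and bounded by $C(1+|s|)$, and let $\Psi_\chi$ be the function $\Psi$ of this channel. Then
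\[
\frac1KI(\xi;Y',\tilde\xi\mid\mathbf G)\to\min_{q'\in[0,1]}\Big\{\iota^*(q')+\frac{h(1-q')}2+\beta\Psi_\chi(q')\Big\}.
\]
\end{lemma}
For $h=0$ this is \cite[Theorem 1]{GLM}, written in terms of mutual information. Appendix~\ref{a:scalar} deduces the case $h>0$.

\begin{proof}[Proof of Proposition~\ref{p:incr}]
By the central limit theorem, $\ent(Y_\mu|S_\mu)$ tends to the corresponding entropy $c(\lambda)$ for a standard Gaussian input. The chain rule gives
\[
I_{n+1}-I_n=K\iota(h)+\ent(Y_{\rm new}\mid\cY,\tilde\xi)-d\,c(\lambda)+o(K).
\]
By Proposition~\ref{p:gauss} and entropy continuity, the entropy term is $\E H_1(\bar A)+o(K)$. By Proposition~\ref{p:univ}, it is $\E H_1(\sqrt Q\mathbf G)+o(K)$.

Apply Lemma~\ref{l:glm} to the channel $s\mapsto\sqrt\lambda\varphi(\sqrt Qs+\sqrt\kappa G,\omega)+Z$. For this channel $\Psi_\chi(q')=\Psi(Qq')-\Psi(Q)$, and the mutual information in the lemma equals
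\[
K\iota(h)+\E H_1(\sqrt Q\mathbf G)-d\big(\Psi(Q)+c(\lambda)\big)+o(K).
\]
The terms $\Psi(Q)$ cancel, and the result follows.
\end{proof}

\section{Concentration of the overlaps}\label{s:overlap}

Let $m=\E[X|\cY]$. By concavity and the I-MMSE relation, $\E\|m\|^2/(nK)\to q$. At fixed rank, differentiability of the limit is known to imply overlap concentration \cite{CI}. We need a stronger consequence of differentiability.

\subsection{Posterior means are nearly Lipschitz}

\begin{theorem}\label{th:lip}
Let $U\in\R^N$ be any bounded random vector and let $0<\delta\le1/2$. In the notation of \eqref{debruijn}, there is a $(6/\delta)$-Lipschitz map $v:\R^N\to\R^N$ such that
\[
\E\|g_1(U_1)-v(U_1)\|^2\le C\Delta,\qquad\Delta:=\cJ(1-\delta)-\cJ(1+\delta)+\delta N,
\]
where $C$ is an absolute constant.
\end{theorem}
\begin{proof}
The idea is that $U_1$ is almost the midpoint of a Wasserstein geodesic, and the velocity field at such a midpoint is Lipschitz.

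Put $J=\cJ(1-\delta)\le2N$. For $\sigma<\sigma'$ in $[1-\delta,1+\delta]$, couple $U_\sigma$ and $U_{\sigma'}$ optimally for the quadratic cost, and let $V=2(U_{\sigma'}-U_\sigma)/(\sigma'-\sigma)$. The heat flow solves the continuity equation with velocity $g_\sigma/2$, so $\E\|V\|^2\le J$, as in \cite{OV}. The entropy increases by at least $(\sigma'-\sigma)(J-\Delta)/2$, so \eqref{cont} gives $\E\langle g_\sigma,V\rangle\ge J-C\Delta$. Since $\E\|g_\sigma\|^2\le J$,
\begin{equation}\label{vel}
\E\|g_\sigma-V\|^2\le C\Delta,\qquad J-C\Delta\le\E\|V\|^2\le J .
\end{equation}

Glue the optimal couplings of $(U_-,U_1)$ and $(U_1,U_+)$, where $U_\pm=U_{1\pm\delta}$, and call their velocities $V_-$ and $V_+$. The resulting coupling of $(U_-,U_+)$ has velocity $(V_-+V_+)/2$. The second moment of this velocity is at most $J$. It is at least that of the optimal coupling, hence at least $J-C\Delta$. It follows that $\E\|V_+-V_-\|^2\le C\Delta$, and that the glued coupling is optimal up to $C\delta^2\Delta$. By Kantorovich duality there is a convex function $F$, with conjugate $F^*$, such that
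\[
\E\big[F(U_-)+F^*(U_+)-\langle U_-,U_+\rangle\big]\le C\delta^2\Delta .
\]

The map $\operatorname{prox}=(I+\partial F)^{-1}$ is $1$-Lipschitz. For $z=\operatorname{prox}(x+y)$, add the inequalities $F(x)\ge F(z)+\langle x+y-z,x-z\rangle$ and $F^*(y)\ge\langle y,z\rangle-F(z)$. This gives the refined Fenchel--Young inequality of \cite{Car},
\[
F(x)+F^*(y)-\langle x,y\rangle\ge\|x-\operatorname{prox}(x+y)\|^2 .
\]
Since $U_-+U_+=2U_1+\frac\delta2(V_+-V_-)$, we get $\E\|U_--\operatorname{prox}(2U_1)\|^2\le C\delta^2\Delta$. Thus $v(y)=\frac2\delta(y-\operatorname{prox}(2y))$ satisfies $\E\|v(U_1)-V_-\|^2\le C\Delta$. Finally, $V_-$ is close to $V_+$, which is close to $g_1(U_1)$ by \eqref{vel}.
\end{proof}

\subsection{Polynomial approximation}

Let $\gamma$ be the standard Gaussian vector that collects all the $\gamma_{ik}$, $\omega_\mu$, $Z_\mu$ and $\widetilde Z_{ik}$. Permutations of the rows and of the columns act on $\gamma$ by permuting its coordinates.

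We write $F\prec b_n$ if $\|F\|_{L^r}\le C_{r,\epsilon}n^\epsilon b_n$ for all $r\ge1$ and $\epsilon>0$, uniformly in any indices. This relation is preserved by products and by maxima over polynomially many indices. The labels (T1)--(T5) refer to Appendix~\ref{a:tools}.

Call a locally Lipschitz map $f(\gamma)\in\R^{n\times K}$ \emph{tame} if it is centered, is equivariant under both kinds of permutations, and satisfies $\|\nabla f\|_\op\prec1$. For example, $X$ is tame.

Let $\mathsf e_r$ be the $r$-th elementary symmetric polynomial. Newton's identities give, for $r\ge2$,
\begin{equation}\label{newton}
\Big|\mathsf e_r(y)-\frac{(\sum_iy_i)^r}{r!}\Big|\le C\|y\|^2\Big(\Big|\sum_iy_i\Big|+\|y\|\Big)^{r-2}.
\end{equation}
Since $\langle a(y),a(z)\rangle=\mathsf e_j((y_iz_i)_i)/K$, it follows that
\begin{equation}\label{kernel}
\langle a(y),a(z)\rangle=\beta\big(\langle y,z\rangle/n\big)^j+o(1)\qquad\text{whenever }\textstyle\sum_iy_i^2z_i^2=O(n).
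\end{equation}

\begin{lemma}\label{l:tame}
Let $f$ be tame, let $q_f=\E f_{11}^2$, and let $J_k\in\R^{d\times n}$ be the Jacobian of $a$ at the column $f_k$. Then
\begin{gather*}
f_{ik}\prec1,\qquad \|f_k\|^2/n-q_f\prec n^{-1/2},\qquad\langle f_k,X_l\rangle\prec\sqrt n\quad(k\ne l),\\
\|A(f)\|_\op\prec1,\qquad\Big\|\sum_kJ_kJ_k^T\Big\|_\op\prec1,\qquad\|J_k\|_\op\prec n^{-1/2},\qquad\|J_k\|\prec1 .
\end{gather*}
\end{lemma}
\begin{proof}
The first line follows from (T2), once we note that
\[
\E\langle f_k,X_l\rangle=\frac1{K-1}\E\Big\langle f_k,\sum_{l'\ne k}X_{l'}\Big\rangle\prec\frac n{\sqrt K}.
\]
The Cauchy--Schwarz inequality gives $\|J_k\|_\op^2\le j\|f_k\|^{2j-2}/K$, and hence the last two bounds.

Let $f^{[r]}=(\prod_{i\in b}f_{ik})_{|b|=r,\,k\le K}$. We show by induction that $\|f^{[r]}\|_\op\prec\sqrt K$ for $0\le r\le j$. The case $r=0$ is clear. By symmetry, every entry of $\E f^{[r]}$ equals $\E\,\mathsf e_r(f_1)/\binom nr$. By (T2), $\sum_if_{i1}\prec\sqrt n$, so \eqref{newton} shows that this entry is $\prec n^{-r/2}$. Thus $\|\E f^{[r]}\|_\op\prec\sqrt K$.

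Let $M_{ik}=\partial f^{[r]}/\partial f_{ik}$. Given $\gamma$, the Gaussian vector $\nabla f\,\gamma'$ has covariance at most $\|\nabla f\|_\op^2I$. By (T2) and Jensen's inequality, it remains to bound $\sum_{ik}\gamma'_{ik}M_{ik}$ for independent standard Gaussians $\gamma'_{ik}$. For a unit vector $y$,
\begin{equation}\label{Mik}
\sum_{i,k}\|M_{ik}^Ty\|^2=\sum_{i,k}\Big(\sum_{b\ni i}y_bf^{[r-1]}_{b\setminus i,k}\Big)^2\le r\|f^{[r-1]}\|_\op^2\prec K .
\end{equation}
The matrix $\sum M_{ik}^TM_{ik}$ is diagonal, with entries $\prec n^r\le CK$. So (T3) completes the induction. The case $r=j$ bounds $A(f)$, and \eqref{Mik} with $r=j$ bounds $\sum_kJ_kJ_k^T$.
\end{proof}

\begin{proposition}\label{p:poly}
For every $\eta>0$ there is a tame polynomial map $f$, of degree bounded independently of $n$, such that $\E\|f-m\|^2\le\eta nK$ for large $n$.
\end{proposition}
\begin{proof}
Write $\cY=U_1$, where $U$ collects $\sqrt\lambda\varphi(S_\mu,\omega_\mu)$ and $\sqrt hX$. Up to scaling, $U_\sigma$ is the data at parameters $(h/\sigma,\lambda/\sigma)$. The functions $\sigma\mapsto\ent(U_\sigma)/(nK)$ are concave. Their limit is differentiable at $\sigma=1$, because $u$ is differentiable and $c(\lambda)$ is smooth. Hence $\limsup_n\Delta/(nK)\to0$ as $\delta\to0$.

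The block of $g_1$ corresponding to $\widetilde Y$ is $\widetilde Y-\sqrt h\,m$. Theorem~\ref{th:lip} therefore gives a function $\hat m$ of $\cY$, with Lipschitz constant independent of $n$, such that $\E\|\hat m-m\|^2\le\eta nK/4$. Averaging over permutations makes $\hat m$ equivariant and preserves both properties.

The Cauchy--Schwarz inequality gives $\|\nabla_XS\|_\op\le\sqrt p\,\|A(X)\|_\op\prec1$, and $\E\|\nabla_XS\|^2=p\binom np$. As a function of $\gamma$, $\hat m$ thus satisfies $\|\nabla\hat m\|_\op\prec1$ and $\E\|\nabla\hat m\|^2\le CnK$.

Let $\Pi_r$ be the projection on Hermite polynomials of degree $r$, and put $f=\sum_{r=1}^\ell\Pi_r\hat m$. The part of $\hat m$ of degree above $\ell$ has second moment at most $CnK/\ell$, and $m$ is centered. The error bound follows for a large fixed $\ell$. Since $\nabla\Pi_r=\Pi_{r-1}\nabla$, (T5) shows that $f$ is tame.
\end{proof}

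From now on $f$ denotes this polynomial and $Q_f=q_f^j$. We write $o_\eta(1)$ for a quantity whose limit superior in $n$, in absolute value, tends to zero with $\eta$. Thus $q_f=q+o_\eta(1)$. Moreover,
\[
K\|a(f_k)-a(m_k)\|^2\le j^2\|f_k-m_k\|^2\max(\|f_k\|,\|m_k\|)^{2j-2}.
\]
As $\|f_k\|^2/n$ concentrates, this gives
\begin{equation}\label{AfAm}
\E\|A(f)-A(m)\|^2=o_\eta(K).
\end{equation}

\subsection{Overlaps and their stability}

Call $\cF=\sigma(\cY,\cV)$ a \emph{small enlargement} if $I(X;\cV|\cY)=o(nK)$. A \emph{replica} is a sample $x$ from the law of $X$ given $\cF$, conditionally independent of everything else.

\begin{proposition}\label{p:overlap}
Let $\cF$ be a small enlargement, $x$ a replica, and $k$ uniform on $[K]$. Then, in probability,
\begin{gather*}
\tfrac1n\langle x_k,X_k\rangle,\quad\tfrac1n\langle x_k,m_k\rangle,\quad\tfrac1n\langle X_k,m_k\rangle,\quad\tfrac1n\|m_k\|^2\ \longrightarrow\ q,\\
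\max_{l\ne k}\tfrac1n|\langle x_k,X_l\rangle|,\quad\max_{l\ne k}\tfrac1n|\langle m_k,X_l\rangle|\ \longrightarrow\ 0 .
\end{gather*}
Moreover, $\E\|\E[A(X)|\cF]-A(m)\|^2=o(K)$.
\end{proposition}
\begin{proof}
Let $Y'=\sqrt\delta X+Z'$, with fresh noise. Then
\[
I(X;Y'|\cY)\le I(X;\cV|\cY)+\frac\delta2\,\E\|X-\E[X|\cF]\|^2 .
\]
The left side is $I_n(h+\delta,\lambda)-I_n(h,\lambda)$. Divide by $\delta nK$, and let $n\to\infty$ and then $\delta\to0$. The error given $\cF$ is thus at least $(1-q-o(1))nK$, which is the error given $\cY$. By orthogonality,
\begin{equation}\label{stab}
\E\|\E[X|\cF]-m\|^2=o(nK)\qquad\text{for every small enlargement.}
\end{equation}

For each $k$, choose $y_k\in\{\pm m_k,\pm X_1,\dots,\pm X_K\}$ to maximize $\langle x_k-m_k,y_k\rangle$. The list of these choices has entropy at most $K\ln(2K+2)=o(nK)$. Hence $\cV$, $X$ and the list together form a small enlargement for the pair $(x,\cY)$, which has the law of $(X,\cY)$. The $y_k$ are measurable for this enlargement. So \eqref{stab} and the Cauchy--Schwarz inequality give
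\[
\E\sum_k\langle x_k-m_k,y_k\rangle=o(nK).
\]

Lemma~\ref{l:tame} and Proposition~\ref{p:poly}, with $\eta\to0$, give the claims on $\|m_k\|^2$ and $\langle m_k,X_l\rangle$. The other overlaps follow from the last display, because $(x,m)$ and $(X,m)$ have the same law. Finally,
\[
\E\|\E[a(X_k)|\cF]-a(m_k)\|^2=\E\langle a(x_k)-a(m_k),a(X_k)-a(m_k)\rangle,
\]
and by \eqref{kernel} each of the four inner products tends to $\beta Q$.
\end{proof}

\section{Universality for the known part of the design}\label{s:univ}

Let $T=(T_{kl})_{k,l\le K}$ be an array of $d\times d$ matrices, with entries $T_{bk,b'l}=(T_{kl})_{bb'}$. Splitting the four indices into row and column indices turns $T$ into a matrix. Let $\fl T$ be the largest operator norm among the four splittings
\[
(bb'\,|\,kl),\qquad(bl\,|\,b'k),\qquad(bkb'\,|\,l),\qquad(bkl\,|\,b').
\]
The following bound is proved in Appendix~\ref{a:hess}.

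\begin{lemma}\label{l:hess}
Uniformly in deterministic $A$ and $T$, $\ \int_1^2|\langle\nabla^2H_\sigma(A),T\rangle|\,d\sigma\prec K\fl T$.
\end{lemma}

We pass from $A(f)$ to a Gaussian matrix by two interpolations, each involving an array with $\fl T\prec n^{-1/2}$.

\subsection{Making the columns independent}

Let $\gamma^{(1)},\dots,\gamma^{(K)}$ be independent copies of $\gamma$. For $\theta\in[0,1]$, let $A_\theta$ be the matrix whose $k$-th column $a_k$ is $a(f_k)$ evaluated at $\sqrt{1-\theta}\,\gamma+\sqrt\theta\,\gamma^{(k)}$. Evaluate $J_k$ and $F_k=\nabla f_k$ at the same point. Then $A_0=A(f)$, and $A_1$ has independent columns. For a smooth function $\Theta$ with polynomially bounded derivatives, Gaussian interpolation gives
\begin{equation}\label{decouple}
\frac d{d\theta}\E\Theta(A_\theta)=-\frac12\E\langle\nabla^2\Theta(A_\theta),T\rangle,\qquad T_{kl}=J_k\tau_{kl}J_l^T,\qquad\tau_{kl}=F_kF_l^T\mathbf 1_{k\ne l}.
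\end{equation}

\begin{lemma}\label{l:off}
Uniformly in $\theta$, we have $\|A_\theta\|_\op\prec1$ and $\fl T\prec n^{-1/2}$.
\end{lemma}
\begin{proof}
Consider the sums $\sum_ka_ka_k^T$, $\sum_kF_k^TF_k$ and $\sum_kJ_kJ_k^T$. Given $\gamma$, each has independent terms. Its conditional mean is unchanged if all the $\gamma^{(k)}$ are replaced by a single copy. By Lemma~\ref{l:tame}, Jensen's inequality and (T4), all three sums have operator norm $\prec1$. Let $\Lambda$ be the norm of the third.

It follows that the block matrix $\tau$ satisfies $\|\tau\|_\op\prec1$, and so $\sum_l\|\tau_{kl}\|^2\prec n$. By exchangeability, $\E\|\tau_{kl}\|^2\prec n/K$. Since $\tau_{kl}$ is a polynomial of bounded degree, (T1) gives
\begin{equation}\label{tau}
\tau_*:=\max_{k,l}\|\tau_{kl}\|\prec\sqrt{n/K}\le Cn^{-1/2}.
\end{equation}

We bound the four splittings in order. Let $M,N,\Gamma,\Gamma',y,z$ have unit norm, and let $\Gamma_k,\Gamma_k'$ denote columns. Then
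\begin{align*}
\Big|\sum_{k,l}N_{kl}\langle M,T_{kl}\rangle\Big|&\le\tau_*\Big(\sum_{k,l}\|J_k^TMJ_l\|^2\Big)^{1/2}\le\tau_*\Lambda,\\
\Big|\sum_{k,l}\Gamma_l^TT_{kl}\Gamma'_k\Big|&\le\tau_*\sum_{k,l}\|J_k^T\Gamma_l\|\,\|J_l^T\Gamma_k'\|\le\tau_*\Lambda,\\
\sum_k\Big\|\sum_ly_lT_{kl}\Big\|^2&\le\max_k\|J_k\|_\op^2\,\|\tau\|_\op^2\,\max_l\|J_l\|^2\prec\frac1n,\\
\sum_{k,l}\|T_{kl}z\|^2&\le\max_k\|J_k\|_\op^2\,\|\tau\|_\op^2\,\Lambda\prec\frac1n .\qedhere
\end{align*}
\end{proof}

\subsection{Making the columns Gaussian}

Let $\Sigma'=\E\,a(f_1)a(f_1)^T$, and let $\Sigma$ be the covariance of $a(f_1)$. By Lemma~\ref{l:tame}, both have operator norm $\prec1/K$, and $\|\E a(f_1)\|^2\prec1/K$. By \eqref{newton}, both have trace $\beta Q_f+o(1)$. Both commute with permutations of $[n]$. The permutation representation on $j$-subsets contains, with multiplicity one, an irreducible component of dimension $\binom nj-\binom n{j-1}=d(1-O(1/n))$. On this component both matrices are scalar, and the rest contributes $\prec1/n$ to their traces. Hence
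\begin{equation}\label{Sigma}
\|\Sigma-(Q_f/K)I\|_1=o(1),\qquad K\Tr\big[(\Sigma')^2\big]=\beta Q_f^2+o(1).
\end{equation}

Let $\hat a_k$ be the centered columns of $A_1$. Each is a polynomial of bounded degree in its own Gaussian vector. Its Stein kernel \cite{NP} is
\[
T_k=\nabla\hat a_k\,D_k^T,\qquad D_k(\gamma)=\int_0^1\E_{\gamma'}\nabla\hat a_k\big(s\gamma+\sqrt{1-s^2}\,\gamma'\big)\,ds .
\]
It satisfies $\E\langle\hat a_k,\nabla\Theta(\hat a_k)\rangle=\E\langle\nabla^2\Theta(\hat a_k),T_k\rangle$ and $\E T_k=\Sigma$.

\begin{lemma}\label{l:diag}
The array $T^\circ_{kl}=(T_k-\Sigma)\mathbf 1_{k=l}$ satisfies $\fl{T^\circ}\prec n^{-1/2}$.
\end{lemma}
\begin{proof}
We have $\nabla\hat a_k=J_kF_k$. Thus $\|\nabla\hat a_k\|_\op\prec n^{-1/2}$, while $\|\nabla\hat a_k\|$ and $\|\sum_k\nabla\hat a_k\nabla\hat a_k^T\|_\op$ are $\prec1$. By Jensen's inequality, $D_k$ obeys the same bounds. The second and third splittings are at most $\max_k\|T_k-\Sigma\|\prec n^{-1/2}$. For the fourth, and a unit vector $z$,
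\[
\sum_k\|(T_k-\Sigma)z\|^2\le2\max_k\|\nabla\hat a_k\|_\op^2\Big\|\sum_kD_kD_k^T\Big\|_\op+2K\|\Sigma\|_\op^2\prec\frac1n .
\]

The first splitting is a matrix whose columns $T_k-\Sigma$ are independent. By (T4), it suffices to show that $\operatorname{Var}\langle M,T_k\rangle\prec1/(nK)$, uniformly over deterministic $M$ of unit norm. Put $c_r=\Pi_r\hat a_k$, and let $\mathcal L$ be the Ornstein--Uhlenbeck generator. Then
\[
\langle M,T_k\rangle=\sum_{r,s\ge1}\frac1s\langle M,\nabla c_r\nabla c_s^T\rangle=\sum_{r,s\ge1}\frac1{2s}(\mathcal L+r+s)(c_r^TMc_s).
\]
The sum is finite, and $\mathcal L$ is bounded on polynomials of bounded degree. The Poincar\'e inequality gives
\[
\operatorname{Var}(c_r^TMc_s)\le2\E\big[\|\nabla c_r\|_\op^2\|Mc_s\|^2+\|\nabla c_s\|_\op^2\|M^Tc_r\|^2\big].
\]
By (T5), $\|\nabla c_r\|_\op^2\prec1/n$. Also $\E\|Mc_s\|^2\le\E\|M\hat a_k\|^2\le\|\Sigma\|_\op$, so $\|Mc_s\|^2\prec1/K$ by (T1). The second term is treated in the same way.
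\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:univ}]
Let $\hat A=A_1-\E A_1$, and let $\mathbf G_\Sigma$ have independent $\cN(0,\Sigma)$ columns. Along the path $\sqrt{1-\theta}\hat A+\sqrt\theta\,\mathbf G_\Sigma$, the derivative of $\E H_\sigma$ is $-\frac12\E\langle\nabla^2H_\sigma,T^\circ\rangle$. Centering $A_1$ costs $o(K)$ by entropy continuity, since $\|\E A_1\|\prec1$. Combining this with \eqref{decouple} and Lemmas~\ref{l:hess}--\ref{l:diag}, we get
\[
\int_1^2\big|\E H_\sigma(A(f))-\E H_\sigma(\mathbf G_\Sigma)\big|\,d\sigma=o(K).
\]
By \eqref{debruijn}, the integrand is $d$-Lipschitz in $\sigma$, so it is $o(K)$ at $\sigma=1$.

By \eqref{AfAm} and Proposition~\ref{p:overlap}, $\E\|\bar A-A(f)\|^2=o_\eta(K)$. By \eqref{Sigma}, the Gaussian matrices can be coupled so that $\E\|\mathbf G_\Sigma-\sqrt Q\mathbf G\|^2=o_\eta(K)$. Apply entropy continuity and let $\eta\to0$.
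\end{proof}

We record one more consequence. Apply \eqref{decouple} to $\Theta(A)=\sum_{k\ne l}(A^TA)_{kl}^2$. For $k\ne l$, its Hessian has entries $4\delta_{bb'}(A^TA)_{kl}+4A_{bl}A_{b'k}$. By Lemma~\ref{l:off}, the derivative in \eqref{decouple} is $\prec Kn^{-1/2}$. For independent columns, $\E\Theta=K(K-1)\Tr[(\Sigma')^2]$. So \eqref{Sigma} gives
\begin{equation}\label{gram}
\E\sum_{k\ne l}\langle a(f_k),a(f_l)\rangle^2=Q_f^2\,d+o(K).
\end{equation}

\section{Gaussian behavior of the unknown part of the design}\label{s:gauss}

\subsection{The posterior covariances add up to a scalar matrix}

Let $w_1,\dots,w_K$ be i.i.d.\ bounded weights of mean one, independent of $\gamma$. Put $W=\operatorname{diag}(w_k)$ and $P(x)=A(x)WA(x)^T-I_d$. Since $\E\,a(X_k)a(X_k)^T=I/K$, we have $\E P(X)=0$.

\begin{lemma}\label{l:unif}
Fix $C_0$. With probability at least $1-e^{-cn}$, for all $k$ and all $y$ with $\|y\|^2\le C_0n$,
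\[
\Big|a(y)^TP(X)a(y)-w_k\langle a(y),a(X_k)\rangle^2\Big|\le C\max_{l\ne k}\frac{|\langle y,X_l\rangle|}n+Cn^{-1/6}.
\]
\end{lemma}
\begin{proof}
Both sides have polynomially bounded Lipschitz constants in $y$, so it suffices to treat a net of size $e^{Cn\ln n}$. Put $t_l=\langle a(y),a(X_l)\rangle^2$ and $\rho_l=|\langle y,X_l\rangle|/n$. The quadratic form equals $\sum_l(w_lt_l-\E w_lt_l)$. By \eqref{newton}, $t_l\le C(\rho_l+n^{-1/2})^{2j}$. Since $\sqrt n\rho_l$ is sub-Gaussian, $\E t_l^2\le C/K^2$.

The terms with $\rho_l\le n^{-1/3}$ are at most $Cn^{-4/3}$, because $j\ge2$. Restricting to them changes the total mean by a superpolynomially small amount. By Bernstein's inequality, their sum is within $n^{-1/6}$ of its mean, except with probability $2\exp(-cn^{7/6})$. This allows a union bound over the net.

For the other terms, let $L=\lceil n^{3/4}\rceil$. There are $e^{o(n)}$ sets of $L$ columns of $X$. Outside an event of probability $e^{-cn}$, each of them forms a matrix of operator norm at most $C\sqrt n$. Then $\sum\rho_l^2\le C$ over any $L$ indices. As $Ln^{-2/3}\to\infty$, fewer than $L$ indices have $\rho_l>n^{-1/3}$. Those different from $k$ contribute at most $C\sum\rho_l^{2j}\le C\max_{l\ne k}\rho_l$.
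\end{proof}

\begin{lemma}\label{l:iso}
Let $\cF$ be a small enlargement for which $W$ is measurable, and let $C_k=\operatorname{Cov}(a(X_k)|\cF)$. Then $\E\|\sum_kw_kC_k-\kappa I\|^2$ is $o(K)$. It is also at most $CK$, with $C$ independent of $\cF$.
\end{lemma}
\begin{proof}
Let $x$ be a replica and put $P_f=A(f)WA(f)^T-QI$. We claim that
\begin{equation}\label{three}
\E\langle P(X),P(x)\rangle,\quad\E\langle P(x),P_f\rangle,\quad\E\|P_f\|^2\quad\text{all equal}\quad K\beta^2Q^2\,\E w_1^2+o_\eta(K).
\end{equation}
The first quantity is $\sum_k\E\,w_k\,a(x_k)^TP(X)a(x_k)$. Apply Lemma~\ref{l:unif} with $y=x_k$, followed by Proposition~\ref{p:overlap} and \eqref{kernel}. Exceptional events are negligible, because all moments involved are polynomially bounded.

For the second, note that $(x,W,m)$ has the law of $(X,W,m)$. Apply Lemma~\ref{l:unif} to $(x,W)$ with $y=f_k$. Proposition~\ref{p:overlap} applies again, since $|\langle f_k-m_k,x_l\rangle|\le C\sqrt n\|f_k-m_k\|$ for every $l$.

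For the third, expand the square and use \eqref{gram} together with the concentration of $\|a(f_k)\|^2$ around $\beta Q_f$. The result is $K\beta^2Q_f^2\E w_1^2+(Q_f-Q)^2d+o(K)$.

By \eqref{three}, $\E\|\E[P(X)|\cF]-P_f\|^2=o_\eta(K)$. With $A_\cF=\E[A(X)|\cF]$, we have
\[
M:=\sum_kw_kC_k-\kappa I=\big(\E[P(X)|\cF]-P_f\big)+\big(A(f)WA(f)^T-A_\cF WA_\cF^T\big).
\]
Both brackets have expected trace norm $o_\eta(K)$, the second by \eqref{AfAm} and Proposition~\ref{p:overlap}. Since $M$ does not depend on $\eta$, $\E\|M\|_1=o(K)$.

Next, $\sum_kw_kC_k$ is a difference of two positive semidefinite matrices, each bounded by a constant times $\E[A(X)A(X)^T|\cF]$. The columns of $A(X)$ are independent, have bounded norm, and have second moment $I/K$. Expanding the cube gives $\E\Tr[(A(X)A(X)^T)^3]\le CK$. Thus $\E\|M\|_3^3\le CK$, and H\"older's inequality $\E\|M\|^2\le(\E\|M\|_1\,\E\|M\|_3^3)^{1/2}$ concludes.
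\end{proof}

\subsection{Proof of Proposition~\ref{p:gauss}}

Let $R=(A(X)-\bar A)\xi$. By Proposition~\ref{p:overlap} and \eqref{kernel}, $\E\|R\|^2=\kappa d+o(K)$. Let $R_\sigma=R+\sqrt\sigma Z'$ with fresh noise, and let $\cF_\sigma$ be generated by $(\cY,\xi,R_\sigma)$. This is a small enlargement, since the added information is at most $\E\|R\|^2/(2\sigma)=O(K)$. Define $g$, $B$ and $\cJ$ as in \eqref{debruijn} for the law of $R_\sigma$ given $(\cY,\xi)$, with $\cJ$ also averaged over $(\cY,\xi)$. We show that $\cJ$ takes its Gaussian value.

Introduce the residuals
\[
\zeta=Z'/\sqrt\sigma-g,\qquad e_k=a(X_k)-\E[a(X_k)|\cF_\sigma].
\]
They have conditional mean zero given $\cF_\sigma$, and $\sum_k\xi_ke_k=-\sigma\zeta$. Hence
\begin{equation}\label{resid}
\sum_k\E\,\xi_k\langle\zeta,e_k\rangle=-\sigma\E\|\zeta\|^2=\sigma\cJ(\sigma)-d .
\end{equation}
The Jacobian of $\E[a(X_k)|\cF_\sigma]$ with respect to $R_\sigma$ is $\Gamma_k=-\E[e_k\zeta^T|\cF_\sigma]$.

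Since $\xi_k$ is a Lipschitz function of a Gaussian variable, it has a bounded Stein kernel \cite{NP}. That is, there is a bounded function $w_k$ of $\xi_k$, of mean one, such that $\E\,\xi_kF(\xi_k)=\E\,w_kF'(\xi_k)$. Differentiate in $\xi_k$ with $(X,\cY,Z')$ fixed. Up to $\cF_\sigma$-measurable terms, the derivatives of $R_\sigma$, $\zeta$ and $e_k$ are $e_k$, $-Be_k$ and $-\Gamma_ke_k$. The measurable terms drop out of the expectation, because each is multiplied by a residual. So \eqref{resid} becomes
\begin{equation}\label{stein}
d-\sigma\cJ(\sigma)=\E\Big\langle B,\sum_kw_kC_k\Big\rangle-\sum_k\E\,w_k\Tr(\Gamma_k^2),\qquad C_k=\operatorname{Cov}(a(X_k)|\cF_\sigma).
\end{equation}

Fix $0<\sigma_0<\sigma_1$. The standard formula for the derivative of a mean-square error reads $\frac d{d\sigma}\E\|e_k\|^2=\E\|\Gamma_k\|^2$. Therefore, by Proposition~\ref{p:overlap},
\[
\int_{\sigma_0}^{\sigma_1}\sum_k\E\|\Gamma_k\|^2d\sigma\le\E\big\|\E[A(X)|\cF_{\sigma_0}]-\bar A\big\|^2=o(K).
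\]
By \eqref{debruijn}, $\int_{\sigma_0}^{\sigma_1}\E\|B\|^2d\sigma\le d/\sigma_0$. Lemma~\ref{l:iso} and the Cauchy--Schwarz inequality then let us replace $\sum_kw_kC_k$ by $\kappa I$ in \eqref{stein}. Since $\E\Tr B=\cJ$,
\[
\int_{\sigma_0}^{\sigma_1}\big|d-(\sigma+\kappa)\cJ(\sigma)\big|\,d\sigma=o(K).
\]

Let $\mathcal D(\sigma)$ be the expected relative entropy of the law of $R_\sigma$ given $(\cY,\xi)$ with respect to $\cN(0,(\sigma+\kappa)I)$. Then
\[
\mathcal D(\sigma)=\frac d2\ln\big(2\pi e(\sigma+\kappa)\big)-\ent(R_\sigma|\cY,\xi)+o(K).
\]
The last two displays and \eqref{debruijn} give $\mathcal D(\sigma_0)=\mathcal D(\sigma_1)+o(K)$. The entropy of $R_{\sigma_1}$ is at least that of its noise, so $\mathcal D(\sigma_1)\le\frac d2\ln(1+\kappa/\sigma_1)+o(K)$. Letting $\sigma_1\to\infty$ yields $\mathcal D(\sigma_0)=o(K)$.

By Talagrand's inequality \cite{Tal}, the expected squared Wasserstein distance between these two laws is $o(K)$. Removing the noise from both changes the distance by at most $2\sqrt{\sigma_0d}$. As $\sigma_0$ is arbitrary, the law of $R$ given $(\cY,\xi)$ is at expected squared distance $o(K)$ from $\cN(0,\kappa I)$. An optimal coupling, chosen conditionally on $(\cY,\xi)$, provides $G$.\qed

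\section{Conclusion and discussion for matrices}\label{s:concl}

We have determined the mutual information of symmetric tensor factorization at rank proportional to $n^{p-1}$, for all $p\ge3$ and for general priors and channels.

The restriction on $p$ is essential at two places. In \eqref{tau}, the dependence between two columns of the posterior mean is of size $\sqrt{n/K}$, which does not vanish for matrices of extensive rank. In Lemma~\ref{l:unif}, the truncated terms must be much smaller than $1/n$, which fails when $j=1$. This is consistent with the failure of the Gaussian ansatz for matrices found in \cite{Mai}.

We have not treated non-symmetric tensors, or the vanishing sampling rates of \cite{Cav}. Our results also say nothing about efficient algorithms: the polynomial of Proposition~\ref{p:poly} is a function of the hidden variables, not of the data.

\begin{thebibliography}{99}\small
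\bibitem{ASS} M. Aizenman, R. Sims, S. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} 68, 2003.
\bibitem{BKR} J. Barbier, J. Ko, A. Rahman. A multiscale cavity method for sublinear-rank symmetric matrix factorization. \emph{Math. Stat. Learn.} 9, 2026.
\bibitem{GLM} J. Barbier, F. Krzakala, N. Macris, L. Miolane, L. Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{PNAS} 116, 2019.
\bibitem{BM} J. Barbier, N. Macris. The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. \emph{Probab. Theory Related Fields} 174, 2019.
\bibitem{Car} G. Carlier. Fenchel--Young inequality with a remainder and applications to convex duality and optimal transport. \emph{SIAM J. Optim.} 33, 2023.
\bibitem{Cav} A. G. Cavaliere, R. Nagasawa, S. Yokoi, T. Obuchi, H. Yoshino. Graphical model for factorization and completion of relatively high rank tensors by sparse sampling. arXiv:2510.17886.
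\bibitem{CI} H.-B. Chen, V. Issa. Differentiability and overlap concentration in optimal Bayesian inference. arXiv:2501.08786.
\bibitem{CMX} H.-B. Chen, J.-C. Mourrat, J. Xia. Statistical inference of finite-rank tensors. arXiv:2104.05360.
\bibitem{CGT} R. Chen, A. Gittens, J. Tropp. The masked sample covariance estimator: an analysis using matrix concentration inequalities. \emph{Inf. Inference} 1, 2012.
\bibitem{Cheng} B. Cheng et al. Large-scale Bayesian tensor reconstruction via approximate message passing. arXiv:2505.16305.
\bibitem{GSV} D. Guo, S. Shamai, S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inf. Theory} 51, 2005.
\bibitem{HP} U. Haagerup, G. Pisier. Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.} 71, 1993.
\bibitem{Kab} Y. Kabashima, F. Krzakala, M. M\'ezard, A. Sakata, L. Zdeborov\'a. Phase transitions and sample complexity in Bayes-optimal matrix factorization. \emph{IEEE Trans. Inf. Theory} 62, 2016.
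\bibitem{LT} M. Ledoux, M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{LM} M. Lelarge, L. Miolane. Fundamental limits of symmetric low-rank matrix estimation. \emph{Probab. Theory Related Fields} 173, 2019.
\bibitem{Les} T. Lesieur, L. Miolane, M. Lelarge, F. Krzakala, L. Zdeborov\'a. Statistical and computational phase transitions in spiked tensor estimation. \emph{ISIT}, 2017.
\bibitem{LBM} C. Luneau, J. Barbier, N. Macris. Mutual information for low-rank even-order symmetric tensor estimation. arXiv:1904.04565.
\bibitem{Mai} A. Maillard, F. Krzakala, M. M\'ezard, L. Zdeborov\'a. Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising. \emph{J. Stat. Mech.}, 2022.
\bibitem{MR} R. H. Morsi, A. Rahman. Equivalence of fixed-rank and rank-one even-order symmetric tensor factorization. arXiv:2609.06971.
\bibitem{Mou} J.-C. Mourrat. Hamilton--Jacobi equations for finite-rank matrix inference. arXiv:1904.05294.
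\bibitem{NP} I. Nourdin, G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.
\bibitem{OV} F. Otto, C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.
\bibitem{Pis} G. Pisier. Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Math.} 1206, 1986.
\bibitem{PW} Y. Polyanskiy, Y. Wu. Wasserstein continuity of entropy and outer bounds for interference channels. \emph{IEEE Trans. Inf. Theory} 62, 2016.
\bibitem{Reeves} G. Reeves. Information-theoretic limits for the matrix tensor product. \emph{IEEE J. Sel. Areas Inf. Theory} 1, 2020.
\bibitem{RM} E. Richard, A. Montanari. A statistical model for tensor PCA. \emph{NeurIPS}, 2014.
\bibitem{Tal} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.
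\end{thebibliography}

\appendix

\section{Properties of the scalar channels}\label{a:scalar}

\paragraph{Smoothing the channel.}
Replace the output in \eqref{model} by the single number $L\varphi_1+\varphi_2+Z$. Dividing by $L$ and rounding recovers $\varphi_1$ with error probability $O(L^{-2})$. By Fano's inequality, the mutual information per observation, and also $\Psi$, change by an amount that tends to zero uniformly as $L\to\infty$.

Next, choose $\varphi\in C_c^\infty$ within $\delta$ of $L\varphi_1+\varphi_2$ in Gaussian $L^2$. The variable $S_\mu$ converges in law to $\cN(0,1)$, and its square is uniformly integrable. The $L^2$ distance with input $S_\mu$ is therefore at most $\delta+o(1)$. By entropy continuity, the mutual information per observation and $\Psi$ change by $O(\delta)$, uniformly in $Q$.

\paragraph{Shape of $\Psi$.}
By this uniform approximation, we may assume that the channel is smooth. Let $\pi_Q(y|z)$ be the output density for the input $z+\sqrt{1-Q}V'$. Along a Brownian motion $z=z_Q$, both $\pi_Q$ and $\partial_z\pi_Q$ are martingales. It\^o's formula gives
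\[
\Psi'(Q)=-\frac12\E\int\frac{(\partial_z\pi_Q)^2}{\pi_Q}\,dy .
\]
This is nonpositive. It is nonincreasing because $(x,y)\mapsto y^2/x$ is convex. These properties also appear in \cite{GLM}.

\paragraph{Smoothing the prior.}
Write $X_{ik}$ as a function of a standard Gaussian variable. Approximate this function within $\delta$ in $L^2$ by a smooth, bounded and Lipschitz $\psi$ of mean zero and variance one. Then $S_\mu$ changes by at most $p\delta$ in $L^2$, so $\ent(Y,\widetilde Y)$ changes by $O(\delta nK)$. The limit of $\ent(Y,\widetilde Y|X)/(nK)$ does not depend on the prior. For the formula itself, concavity of $q\mapsto\Psi(q^p)$ gives
\[
\Phi(\alpha,h)=\inf_{r\ge0}\{\iota(h+r)+\Lambda(r)\},\qquad\Lambda(r)=\max_q\{\alpha\Psi(q^p)-r(1-q)/2\}.
\]
The function $\Lambda$ decreases to zero. Restricting to $r\le r_0$ changes the infimum by at most $\Lambda(r_0)$, whatever the prior. On bounded intervals $\iota$ changes by $O(\delta)$. This completes the reduction to smooth models.

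\paragraph{Proof of Lemma~\ref{l:glm} for $h>0$.}
By the first reduction above, the case $h=0$ also covers channels that reveal a random type for each observation. Add about $hK/\epsilon$ observations of a second type, with channel $s\mapsto\sqrt\epsilon s+Z$. Fluctuations in the number of observations of each type cost $o(K)$.

The design $\mathbf G'$ of the new observations satisfies $\|\epsilon\mathbf G'^T\mathbf G'-hI\|_\op=O(\sqrt\epsilon)$ with high probability. These observations therefore lie between side channels of strengths $h\pm O(\sqrt\epsilon)$, in the order of degradation. Their contribution to the formula is $\frac h{2\epsilon}\ln(1+\epsilon(1-q'))$, which tends uniformly to $h(1-q')/2$. Let $\epsilon\to0$.

\paragraph{Proof of Corollary~\ref{cor:sign}.}
Here $\Psi(0)=\iota^*(1)=\ln2$ and $\Psi(1)=\iota^*(0)=0$. It suffices to show that $\iota^*(q)+\Psi(q^p)\ge\ln2$ for all $q$. A random sign with mean $b$ has entropy at least $(1-b^2)\ln2$. By the arcsine formula,
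\[
\Psi(q^p)\ge\ln2-F(q),\qquad F(q)=\frac{2\ln2}\pi\arcsin(q^3).
\]
We check that $\iota^*\ge F$. We have $2\iota'(r)=e^{-r/2}\,\E\operatorname{sech}(\sqrt rZ_0)$, so
\[
1-r\le e^{-r/2}(1+r)^{-1/2}\le2\iota'(r)\le e^{-r/2}.
\]

For $q\le1/2$, the first bound gives $\iota^*(q)\ge q^2/4$. This suffices, because $F(q)/q^2$ is increasing and $F(1/2)<0.056$.

Integrating the second bound gives $\iota(r)\ge\sqrt{2\pi e}\;\mathbb P(1\le Z_0\le\sqrt{1+r})$. Hence $\iota(5/4)>0.379$ and $\iota(3)>0.561$, and
\[
\iota^*(q)\ge\max\{0.379-0.625(1-q),\ 0.561-1.5(1-q)\}.
\]
The function $F$ is convex, with $F(0.8)<0.238$ and $F(0.95)<0.455$. Comparing at the endpoints, the first line exceeds $F$ on $[0.5,0.8]$ and the second on $[0.8,0.95]$.

For $x=1-q\le0.05$, the upper bound on $\iota'$ gives $\iota(r)\ge\ln2-e^{-r/2}$. Taking $e^{-r/2}=x$, we get $\ln2-\iota^*(q)\le x(1-\ln x)\le0.9\sqrt x$. On the other hand, $\ln2-F(q)\ge\frac{2\ln2}\pi\sqrt{2(1-q^3)}\ge\sqrt x$.\qed

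\section{Hessian of the function $H_\sigma$}\label{a:hess}

We prove Lemma~\ref{l:hess}. Write the output as $Y=\chi(A\xi)+\sqrt\sigma Z$, where $\chi$ acts entrywise, depends on $(G,\omega)$, and has bounded derivatives. Let $\pi_A(y|\tilde\xi)$ be the conditional density of $Y$. Put $\ell(A,A')=\E_A\ln\pi_{A'}(Y|\tilde\xi)$, so that $H_\sigma(A)=-\ell(A,A)$.

On the diagonal, $\partial_2\ell=0$. Hence $\partial_1\partial_2\ell=-\partial_2^2\ell$ there, and this is the Fisher information in $A$. So $-\nabla^2H_\sigma$ is the sum of $\partial_1^2\ell$ and the Fisher information. Define
\[
M=-\operatorname{diag}(\chi')B_\sigma\operatorname{diag}(\chi')-\operatorname{diag}(\chi''g_\sigma),\qquad\nu=\sigma^{-1/2}\,\E[\chi'Z\mid Y,\xi],
\]
with entrywise products of vectors. The score in $A$ is the posterior mean of $\nu\xi^T$. If $(\nu',\xi')$ is a conditionally independent copy of $(\nu,\xi)$ given $(Y,\tilde\xi)$, we obtain
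\begin{equation}\label{hess}
-\langle\nabla^2H_\sigma(A),T\rangle=\E\Big\langle M,\sum_{k,l}\xi_k\xi_lT_{kl}\Big\rangle+\E\,\nu'^T\,T[\nu,\xi]\,\xi',
\end{equation}
where $T[\nu,\xi]_{b'l}=\sum_{b,k}\nu_b\xi_kT_{bk,b'l}$.

For the first term, \eqref{debruijn} gives $\int_1^2\E\|M\|^2d\sigma\le CK$. The first splitting gives $\|\sum_k\xi_k^2T_{kk}\|^2\le CK\fl T^2$. The third gives
\[
\E\Big\|\sum_{k\ne l}\xi_k\xi_lT_{kl}\Big\|^2\le2\sum_{k,l}\|T_{kl}\|^2\le2K\fl T^2 .
\]
So the first term of \eqref{hess} contributes at most $CK\fl T$.

For the second term, $\E\|\nu'\|^2\|\xi'\|^2\le CK^2$. By Jensen's inequality, the contraction principle and symmetrization \cite{LT},
\[
\E\|T[\nu,\xi]\|_\op^2\le C\,\E\|T[Z,\xi]\|_\op^2\le C\,\E\|T[Z,Z']\|_\op^2,
\]
where $Z'$ is an independent standard Gaussian vector. Apply (T3) in $Z$ and then in $Z'$, as in \cite{HP}. Each of the indices $b$ and $k$ is attached either to the row index $b'$ or to the column index $l$. These are exactly the four splittings, so $\|T[Z,Z']\|_\op\prec\fl T$. The Cauchy--Schwarz inequality completes the proof.\qed

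\section{Concentration tools}\label{a:tools}

Here $\gamma$ and $\gamma'$ are independent standard Gaussian vectors, and all dimensions are polynomial in $n$.

\begin{itemize}
\item[(T1)] \emph{Hypercontractivity} \cite{LT}. If $F(\gamma)$ is a polynomial of degree at most $\ell$ with values in a normed space, then $\|F\|_{L^r}\le C_{r,\ell}\|F\|_{L^2}$.

\item[(T2)] \emph{Maurey--Pisier inequality} \cite{Pis}. For a locally Lipschitz $F$ with values in a normed space, $\|F-\E F\|_{L^r}\le\frac\pi2\|\nabla F(\gamma)\gamma'\|_{L^r}$. In particular, for real $F$, $\|\nabla F\|\prec b_n$ implies $F-\E F\prec b_n$.

\item[(T3)] \emph{Noncommutative Khintchine inequality} \cite{HP}. For deterministic matrices $M_i$,
\[
\Big\|\sum_i\gamma_iM_i\Big\|_\op\prec\Big\|\sum_iM_iM_i^T\Big\|_\op^{1/2}+\Big\|\sum_iM_i^TM_i\Big\|_\op^{1/2}.
\]

\item[(T4)] \emph{Matrix Rosenthal inequality} \cite{CGT}. Let $M_k$ be independent positive semidefinite matrices. For $r\ge1$, the $L^r$ norm of $\|\sum_kM_k\|_\op$ is at most $2\|\sum_k\E M_k\|_\op+C_r\ln n\,\big\|\max_k\|M_k\|_\op\big\|_{L^r}$.

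\item[(T5)] \emph{Hermite projections.} If $F(\gamma)$ is matrix-valued and $\|F\|_\op\prec b_n$, then $\|\Pi_rF\|_\op\prec b_n$ for each fixed $r$.
\end{itemize}

The last statement follows from the classical argument for $K$-convexity, which we recall. Work in $L^2$ with the operator norm. For $s\in[0,1/2]$, the sum $\sum_rs^r\Pi_rF$ is an Ornstein--Uhlenbeck average of $F$, so its norm is at most that of $F$. Comparing with the Frobenius norm shows that the tail beyond degree $\ell=C\ln n$ also has norm at most that of $F$. The remaining part is a polynomial of degree $\ell$ in $s$. Markov's inequality for polynomials bounds its coefficient $\Pi_rF$ by $C_r\ell^{2r}$ times the norm of $F$. Now apply (T1).

\end{document}
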